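\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\ol}{\overline}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Generic Failure of Widom's Conjecture]{Verblunsky Coefficients and the Generic Failure of Widom's Conjecture on Toeplitz Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Widom's conjecture that the eigenvalues of large Toeplitz matrices are distributed like the values of the symbol unless the symbol continues analytically to an annulus on one side of the unit circle. For a Baire generic symbol in $C^k$, $2\le k\le\infty$, the eigenvalue counting measures have no limit at all. The same holds in Gevrey and quasianalytic classes. For a generic symbol that traces a Jordan curve, we find every limit point: they are the probability measures on and inside the curve that have the same moments as the symbol. We treat the characteristic polynomial as a Verblunsky coefficient of a complex weight and linearize it by summing the Szeg\H{o} recursion.
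\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Our subject is the large $n$ behavior of the eigenvalues of the Toeplitz matrices
\begin{equation}\label{1.1}
T_n(a)=\bigl(\hat a(j-k)\bigr)_{j,k=0}^{n-1},\qquad
\hat a(k)=\int a(e^{i\theta})e^{-ik\theta}\,\frac{d\theta}{2\pi},
\end{equation}
where the symbol $a$ is a bounded complex function on the unit circle $\partial\bbD$. Let $\mu_n(a)$ give mass $1/n$ to each eigenvalue, counted with algebraic multiplicity. Let $\nu_a$ be the image of $d\theta/2\pi$ under $a$. The eigenvalues are \emph{canonically distributed} if
\begin{equation}\label{1.2}
\mu_n(a)\to\nu_a\quad\text{weakly as } n\to\infty .
\end{equation}
The question is which symbols obey \eqref{1.2}. The relevant earlier work is as follows.

\begin{enumerate}
\item[A.] Szeg\H{o} proved \eqref{1.2} for real $a$; see \cite{BS}. Tilli \cite{Til} proved it when the essential range of $a$ has empty interior and connected complement.

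\item[B.] For Laurent polynomials (Schmidt--Spitzer \cite{SS}, Hirschman \cite{Hir}) and rational symbols (Day \cite{Day}), $\mu_n(a)$ has a limit, which is usually not $\nu_a$. The reason is that
\begin{equation}\label{1.3}
T_n(a(s\,\cdot))=\Lambda T_n(a)\Lambda^{-1},\qquad \Lambda=\operatorname{diag}(1,s,\dots,s^{n-1}),
\end{equation}
so the eigenvalues do not single out the unit circle.

\item[C.] Widom \cite{W90,W94} conjectured that this is the only obstruction: \emph{\eqref{1.2} holds unless $a$ extends analytically to an annulus $r<|z|<1$ or $1<|z|<R$.} He proved it for several classes of symbols, among them continuous, piecewise smooth symbols with exactly one singular point. Basor--Morrison \cite{BM} treated symbols of Fisher--Hartwig type. See also \cite[Ch.~5]{BS}.

\item[D.] B\"ottcher--Grudsky \cite{BG} showed that the limiting set of the spectra depends discontinuously on the symbol. This is the closest negative result we know. In the other direction, small random perturbations of the matrix restore \eqref{1.2} \cite{BPZ,SV}.

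\item[E.] Simon \cite{Sim} studied positive weights whose Verblunsky coefficients decay exponentially. By iterating the Szeg\H{o} recursion, he showed that these coefficients agree, up to an exponentially smaller error, with the Laurent coefficients of a ratio of Szeg\H{o} functions. (He credits the sharp order of the error to Deift and Ostensson.) He viewed this as a Born approximation, and he solved an inverse problem by feeding the direct estimates back into themselves.
\end{enumerate}

We will use the idea in E to show that the conjecture in C is false. An extension as in C makes $\hat a(k)$ decay exponentially in one direction. So the conjecture predicts \eqref{1.2} whenever
\begin{equation}\label{1.4}
\limsup_{k\to\infty}|\hat a(k)|^{1/k}=\limsup_{k\to\infty}|\hat a(-k)|^{1/k}=1 .
\end{equation}
We construct a $C^\infty$ symbol, close to $z^{-1}$ and obeying \eqref{1.4}, such that for infinitely many $n$ at least $99$ percent of the eigenvalues of $T_n(a)$ equal $0$. We also show that failure is typical: \emph{a generic smooth symbol obeys \eqref{1.4}, and its measures $\mu_n(a)$ do not converge.} For generic symbols tracing a Jordan curve, we determine all the limit points.

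The link with E is this. If $a$ winds $-1$ times about $\lambda$, then $\det(\lambda-T_n(a))$ is, up to a nonzero factor, a Verblunsky coefficient of the complex weight $z(a(z)-\lambda)$. A Born approximation tells us how it responds to a change in the high Fourier coefficients of $a$. Inverting that response, we prescribe $cn$ eigenvalues by an exponentially small change of a Laurent polynomial $a$. The exponential rate depends on the behavior of $a$ off the circle, but $c$ depends only on $C^2$ data on the circle. So the effect survives a passage to nonanalytic limits.

Section~\ref{s2} proves the Born approximation and Section~\ref{s3} illustrates it. Section~\ref{s4} states the main theorems and reduces them to two results, which are proved in Sections~\ref{s5}--\ref{s7}.

\section{The Born Approximation}\label{s2}

We write $D_n=\det T_n$, and $[z^k]f$ for the coefficient of $z^k$ in $f$. For a polynomial or a vector, $\|\cdot\|_1$ is the sum of the moduli of the coefficients. Adapting a notation of \cite{Sim}, we write $\tO(x_n)$ for a quantity bounded by $e^{\eps n}x_n$ for every $\eps>0$ and all $n\ge n(\eps)$.

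Call $a\in C^1(\partial\bbD)$ \emph{transversal} if its derivative never vanishes and its only self-intersections are transversal double points. If there are no double points, $a$ is an \emph{embedding}. Transversal symbols form an open set in $C^1$. A small perturbation moves the components of $\bbC\setminus a(\partial\bbD)$ slightly and preserves their winding numbers. By Sard's theorem, transversal symbols are dense among the Laurent polynomials of degree at most $d$, for each $d\ge1$, because the values at three points, or the derivative at one, can be varied freely.

\begin{definition}
A \emph{well} of a transversal symbol is a component $\Omega$ of $\bbC\setminus a(\partial\bbD)$ on which the winding number of $a$ is negative and takes its least value. We denote this value by $-\kappa$.
\end{definition}

Winding numbers of adjacent components differ by one, so $a(z)$ or $a(1/z)$ has a well. These two symbols have transposed Toeplitz matrices.

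For the rest of this section, $a$ is a transversal Laurent polynomial of degree at most $d$ with a well $\Omega$. A point $\lambda_0\in\partial\Omega$ has one or two preimages on $\partial\bbD$. Let $\zeta_i(\lambda)$ be the corresponding local inverses of $a$. Near $\lambda_0$, the winding number is a constant plus $\#\{i\mid|\zeta_i(\lambda)|<1\}$. By transversality, all patterns of inequalities occur. Since the winding number is least on $\Omega$,
\begin{equation}\label{2.1}
\Omega=\{\lambda\mid |\zeta_i(\lambda)|>1\text{ for all }i\}\quad\text{near }\lambda_0 .
\end{equation}
Also $\Omega$ is bounded and simply connected. Hence it is a Jordan domain with piecewise analytic boundary, whose corners have angles in $(0,\pi)$.

By \eqref{2.1} and the argument principle, $z^d(a(z)-\lambda)$ has exactly $d-\kappa$ zeros $z_j(\lambda)$ in $\bbD$ for every $\lambda\in\ol\Omega$. By compactness, there are $r<1$ and a smooth Jordan domain $W\supset\ol\Omega$ such that, for $\lambda\in\ol W$, exactly $d-\kappa$ zeros $z_j(\lambda)$ lie in $|z|<r$ and none lies on $|z|=r$. Factor
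\begin{equation}\label{2.2}
b_\lambda(z)\equiv z^\kappa(a(z)-\lambda)=b_-(z,\lambda)\,b_+(z,\lambda),\qquad
b_-=\prod_{j=1}^{d-\kappa}\Bigl(1-\frac{z_j(\lambda)}{z}\Bigr).
\end{equation}
Both factors are analytic in $\lambda$ near $\ol W$, and $b_+$ is a polynomial in $z$.

Let $\rho(\lambda)\in(r,\infty]$ be the least modulus of a zero of $b_+(\cdot,\lambda)$. It is continuous, exceeds $1$ on $\Omega$, and equals $\min_i|\zeta_i|$ near $\lambda_0\in\partial\Omega$. For small $t\ge0$, put
\[
\Omega_t=\{\lambda\in\Omega\mid\rho(\lambda)>e^t\}.
\]
Then $\partial\Omega_t$ is piecewise analytic and tends to $\partial\Omega$ as $t\downarrow0$. Finally, define $\phi_k$ by
\begin{equation}\label{2.3}
b_+(z,\lambda)^{-2}=\sum_{k=0}^\infty\phi_k(\lambda)z^k,\qquad \phi_k=0\ \text{ for }k<0 .
\end{equation}
By Cauchy's estimate,
\begin{equation}\label{2.4}
|\phi_k(\lambda)|\le C_s s^{-k}\qquad(\lambda\in\ol{\Omega_t},\ 0<s<e^t).
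\end{equation}

\begin{theorem}\label{T2.1}
Fix $\gamma>0$ and a small $t>0$. For all large $n$ and all
\begin{equation}\label{2.5}
p(z)=\sum_{k=0}^L y_kz^{n-1-k},\qquad L<n,\quad\|p\|_1\le e^{-\gamma n},
\end{equation}
there is a matrix $Y(\lambda,p)=(Y_{ij})_{i,j=0}^{\kappa-1}$, jointly continuous and analytic in $\lambda$ near $\ol\Omega$, with the following properties.
\begin{enumerate}
\item[(a)] $\det Y(\lambda,p)$ is $\det(\lambda-T_n(a+p))$ times an analytic function with no zeros in $\ol\Omega$.
\item[(b)] $Y(\lambda,0)=\tO(e^{-tn})$, uniformly on $\ol{\Omega_t}$.
\item[(c)] Uniformly in $\lambda\in\ol\Omega$ and in $p$,
\begin{equation}\label{2.6}
Y_{ij}(\lambda,p)=Y_{ij}(\lambda,0)-\sum_{k=0}^Ly_k\phi_{k-i-j}(\lambda)
+\tO\bigl(r^{n-L}\|p\|_1+\|p\|_1^2\bigr).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remarks}
1. For a positive weight, $b_-/b_+$ is a multiple of the ratio of Szeg\H{o} functions in \cite{Sim}. When $\kappa=1$, the linear term in \eqref{2.6} is $-[z^n](zp\,b_+^{-2})$. This is the first variation of $[z^n](b_-/b_+)$ when $b_+$ is replaced by $b_++zp/b_-$.

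2. The reduction to a $\kappa\times\kappa$ determinant in (a) is classical; see \cite{BW}.
\end{remarks}

We start from the finite section theorem (\cite{GF}; \cite[Ch.~2]{BS}): \emph{if $b$ is continuous and nonvanishing on $\partial\bbD$ with winding number $0$, then $T_n(b)$ is invertible for large $n$ and the norms of the inverses are bounded.} This holds uniformly on compact families of such $b$, since $\|T_n(b)\|\le\|b\|_\infty$.

Identify vectors with polynomials, and let $u_n=T_{n+1}(b_\lambda)^{-1}1$ be the first column of the inverse. Part (b) of the next lemma is a complex version of \cite[Lemma~2.2(c)]{Sim}, and we prove it in the same way.

\begin{lemma}\label{L2.2}
{\rm(a)} Let $t\ge0$ be small and $r\le s<e^t$. For large $n$ and all $\lambda\in\ol{\Omega_t}$,
\begin{equation}\label{2.7}
\bigl|(T_n(b_\lambda)^{-1})_{jk}\bigr|\le C_ss^{k-j}.
\end{equation}
In particular, $\|T_n(b_\lambda)^{-1}\|=\tO(1)$ on $\ol\Omega$.

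{\rm(b)} Uniformly in $\lambda\in\ol\Omega$ and $0\le j\le n$,
\begin{equation}\label{2.8}
[z^j]u_n=[z^j]b_+^{-1}+\tO(r^{n-j}).
\end{equation}
\end{lemma}

\begin{proof}
(a) The symbols $b_\lambda(s\,\cdot)$ are nonvanishing with winding number $0$. Apply the finite section theorem and \eqref{1.3}. For the last claim, take $t=0$ and $s$ close to $1$.

(b) Write $b=b_\lambda$, fix $s\in(r,1)$, and let $n$ be large. Put $\chi_n=D_{n+1}(b)/D_n(b)$. Then $1/\chi_n=u_n(0)$ is bounded. So is the Schur complement
\[
\chi_n=\hat b(0)-\sum_{j,k=1}^n\hat b(-j)\,(T_n(b)^{-1})_{j-1,k-1}\,\hat b(k),
\]
since only boundedly many indices contribute.

Let $\Psi_n=\chi_nu_n$ and $\Phi_n=\chi_nT_{n+1}(b)^{-1}z^n$. Then $\Psi_n$ is the unique polynomial of degree at most $n$ with $\Psi_n(0)=1$ and $[z^j](b\Psi_n)=0$ for $1\le j\le n$. Likewise, $\Phi_n$ is the unique monic polynomial of degree $n$ with $[z^j](b\Phi_n)=0$ for $0\le j<n$. Moreover $[z^0](b\Psi_n)=[z^n](b\Phi_n)=\chi_n$. Set
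\[
\alpha_n=\chi_n^{-1}[z^{n+1}](b\Psi_n),\qquad\beta_n=\chi_n^{-1}[z^{-1}](b\Phi_n).
\]
Uniqueness gives the Szeg\H{o} recursion, in Baxter's form \cite{Bax}:
\begin{equation}\label{2.9}
\Psi_{n+1}=\Psi_n-\alpha_nz\Phi_n,\qquad
\Phi_{n+1}=z\Phi_n-\beta_n\Psi_n,\qquad
\chi_{n+1}=\chi_n(1-\alpha_n\beta_n).
\end{equation}
By \eqref{2.7} at the radii $s$ and $r$,
\[
|[z^j]\Psi_n|\le Cs^{-j},\qquad|[z^j]\Phi_n|\le Cr^{n-j}.
\]
Since $\alpha_n=-[z^{n+1}]\Psi_{n+1}$ and $\beta_n=-\Phi_{n+1}(0)$, we get $\alpha_n=O(s^{-n})$ and $\beta_n=O(r^n)$.

Now sum \eqref{2.9} from $n$ to infinity. We find $\chi_n=\chi+O((r/s)^n)$ with $\chi$ bounded away from $0$. On $|z|\le r$ we have $|\Psi_{k+1}-\Psi_k|\le C(k+1)(r/s)^k$, so $\Psi_n$ converges uniformly there to some $\Psi$. For $j\le n$,
\begin{equation}\label{2.10}
|[z^j](\Psi_n-\Psi)|\le C\sum_{k\ge n}s^{-k}r^{k-j}\le Cs^{-n}r^{n-j}.
\end{equation}
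On $|z|=r$, the function $b\Psi$ has no positive powers and has constant term $\chi$. Hence $b_+\Psi=b\Psi/b_-$ is analytic on both sides of this circle and equals $\chi$ at infinity. So $\Psi=\chi/b_+$.

Divide \eqref{2.10} by $\chi_n$. Replacing $\chi_n$ by $\chi$ costs $Cs^{-j}(r/s)^n\le Cs^{-n}r^{n-j}$. As $s$ can be taken arbitrarily close to $1$, \eqref{2.8} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2.1}]
Let $m=n+\kappa-1$, $T=T_{m+1}(b_\lambda)$ and $V=T_{m+1}(z^\kappa p)$. Since $\|V\|\le\|p\|_1$, Lemma~\ref{L2.2}(a) shows that $T+V$ is invertible on $\ol\Omega$ and
\begin{equation}\label{2.11}
(T+V)^{-1}=T^{-1}-T^{-1}VT^{-1}+\tO(\|p\|_1^2).
\end{equation}
On polynomials of degree at most $m$, use the bilinear form $\langle f,g\rangle=[z^m](fg)$. Toeplitz matrices are symmetric for it, because $\langle f,T_{m+1}(b)g\rangle=[z^m](fbg)$.

For $0\le j<\kappa$, put $f_j=T(z^ju_{m-j})$. By the definition of $u_{m-j}$, this is a monic polynomial of degree $j$. Its coefficients are bounded, by \eqref{2.7}. Define
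\[
Y_{ij}(\lambda,p)=\langle f_i,(T+V)^{-1}f_j\rangle .
\]

(a) Replacing each $f_j$ by $z^j$ does not change $\det Y$. So $\pm\det Y$ is the minor of $(T+V)^{-1}$ with rows $n,\dots,m$ and columns $0,\dots,\kappa-1$. By Jacobi's identity, $\pm\det Y\det(T+V)$ is the minor of $T+V$ with rows $\kappa,\dots,m$ and columns $0,\dots,n-1$. That submatrix is $T_n(a+p)-\lambda$.

(b) $Y_{ij}(\lambda,0)=\langle f_i,z^ju_{m-j}\rangle$ involves only the top $\kappa$ coefficients of $u_{m-j}$. Use \eqref{2.7} with $s$ close to $e^t$.

(c) Since $z^\kappa p=\sum_k y_kz^{m-k}$, symmetry gives
\[
\langle f_i,T^{-1}VT^{-1}f_j\rangle=\sum_{k=0}^Ly_k\,[z^{k-i-j}](u_{m-i}u_{m-j}).
\]
The coefficients of $u_{m-i}$, $u_{m-j}$ and $b_+^{-1}$ of index at most $L$ are $\tO(1)$. So by \eqref{2.8}, the factor multiplying $y_k$ is $\phi_{k-i-j}+\tO(r^{n-L})$. Now use \eqref{2.11}.
\end{proof}

\section{Two Examples}\label{s3}

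The first example shows how eigenvalues can be moved. The second shows what cannot be changed.

\begin{example}[The Jordan block]\label{E3.1}
Let $a=z^{-1}$. Then $\Omega=\bbD$, $\kappa=1$, $b_-=1$, $b_+=1-\lambda z$ and $\phi_k=(k+1)\lambda^k$. If $L<n/2$ in \eqref{2.5}, the Born approximation is exact:
\[
\det(\lambda-T_n(a+p))=[z^n](1-\lambda z+zp)^{-1}=\lambda^n-\sum_{k=0}^L(k+1)y_k\lambda^k .
\]
To make $\xi\in\bbD$ an eigenvalue of multiplicity at least $N\le n/2$, let the sum be the Taylor polynomial of $\lambda^n$ at $\xi$ of degree $N-1$. Then $\|p\|_1\le\sum_{j<N}\binom nj2^j|\xi|^{n-j}$. This is exponentially small if $N\le cn$ with $c$ small.
\end{example}

\begin{example}[The ellipse]\label{E3.2}
Let $a=z^{-1}+qz$ with $0<q<1$. The eigenvalues are $2\sqrt q\cos(j\pi/(n+1))$. So $\mu_n(a)$ tends to the arcsine law on the focal segment of the ellipse $a(\partial\bbD)$. This law is not $\nu_a$, but it has the same moments: both have $\int\lambda^{2k}=\binom{2k}{k}q^k$ and $\int\lambda^{2k+1}=0$.
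\end{example}

Both symbols are analytic, so neither contradicts Widom. They suggest, however, that small perturbations can move eigenvalues inside the curve subject only to the moment conditions. We make this precise next.

\section{Main Results and Their Reduction}\label{s4}

\begin{definition}
A Fr\'echet space $X$, continuously contained in $C^2(\partial\bbD)$, is \emph{admissible} if the Laurent polynomials form a dense subspace and every continuous seminorm $q$ obeys $\limsup_{|k|\to\infty}q(z^k)^{1/|k|}\le1$. A property is \emph{generic} if it holds outside a meager subset of $X$.
\end{definition}

The spaces $C^k$, $2\le k\le\infty$, are admissible. So is the space with norm $\sum w_k|\hat a(k)|$ whenever $w_k\ge1+k^2$ and $\log w_k=o(|k|)$. This covers Gevrey and quasianalytic weights. Throughout, $X$ is admissible.

\begin{theorem}\label{T4.1}
A generic $a\in X$ obeys \eqref{1.4}, and $\mu_n(a)$ does not converge. In particular, Widom's conjecture fails for a generic symbol in $X$.
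\end{theorem}

For an embedding $a$, let $\Omega_a$ be the inside of the curve. Let $\mathfrak M(a)$ be the set of probability measures $\mu$ on $\ol{\Omega_a}$ with
\begin{equation}\label{4.1}
\int\lambda^k\,d\mu(\lambda)=\int a(e^{i\theta})^k\,\frac{d\theta}{2\pi},\qquad k=1,2,\dots
\end{equation}

\begin{theorem}\label{T4.2}
For a generic embedding $a\in X$, the set of weak limit points of $\mu_n(a)$ is exactly $\mathfrak M(a)$.
\end{theorem}

\begin{theorem}\label{T4.3}
Let $0<\eps<\frac12$. There is $\xi\ne0$ such that every neighborhood of $z^{-1}$ in $X$ contains a symbol $a$ that obeys \eqref{1.4} and has the following property: each of $0$ and $\xi$ is, for infinitely many $n$, an eigenvalue of $T_n(a)$ of algebraic multiplicity at least $(1-\eps)n$.

There is also a symbol analytic near $\partial\bbD$ with this last property.
\end{theorem}

\begin{remarks}
1. By the last assertion, the existence of a limit measure, known for rational symbols, does not extend to analytic ones.

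2. The values of $n$ that we construct are sparse. We make no claim about weakened forms of the conjecture that ask for \eqref{1.2} only along a subsequence. Note that $\nu_a$ is one of the limit points in Theorem~\ref{T4.2}.
\end{remarks}

All three theorems come from an inverse eigenvalue theorem, whose statement needs two notions. Let $a$ be a transversal Laurent polynomial with a well $\Omega$. Let $\mathcal H$ be the space of bounded analytic functions on $\bbC\setminus\ol\Omega$ that vanish at infinity, with the sup norm $\|\cdot\|$. For $h\in\mathcal H$ and $f$ analytic near $\ol\Omega$, put
\begin{equation}\label{4.2}
\ell_h(f)=\frac1{2\pi i}\oint h(\lambda)f(\lambda)\,d\lambda,
\end{equation}
where the contour closely surrounds $\ol\Omega$.

\begin{definition}
The pair $(a,\Omega)$ is \emph{complete} if $h=0$ is the only $h\in\mathcal H$ with $\ell_h(\phi_k)=0$ for all $k$.
\end{definition}

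\begin{definition}
Let $\sigma=\sum_jc_j\delta_{\xi_j}$ be a finite sum with $c_j>0$ and distinct $\xi_j\in\Omega$. Let $g_\sigma=\sum_jc_jg_\Omega(\cdot,\xi_j)$, where $g_\Omega(\lambda,\xi)\sim-\log|\lambda-\xi|$ is the Green's function. Put
\begin{equation}\label{4.3}
\Theta(\sigma)=\limsup_{\Omega\ni\lambda\to\partial\Omega}\frac{g_\sigma(\lambda)}{\log\rho(\lambda)} .
\end{equation}
We call $\sigma$ \emph{light} if $\kappa=1$ and $\Theta(\sigma)<1$, or if $\kappa\ge2$ and $\Theta(\sigma)<\frac1{10}$.
\end{definition}

\begin{theorem}\label{T4.4}
Let $(a,\Omega)$ be complete and $\sigma$ light. There is $\gamma>0$ such that, for every large $n$, some polynomial
\[
p_n\in\operatorname{span}\{z^k\mid\gamma n\le k<n\},\qquad\|p_n\|_1\le e^{-\gamma n},
\]
makes each $\xi_j$ an eigenvalue of $T_n(a+p_n)$ of algebraic multiplicity at least $\lfloor c_jn\rfloor$.
\end{theorem}

Note that $p_n\to0$ in $X$, and also uniformly on a neighborhood of $\partial\bbD$.

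\begin{theorem}\label{T4.5}
{\rm(a)} A transversal Laurent polynomial with a well is a limit in $X$ of Laurent polynomials that are complete for the corresponding well.

{\rm(b)} There is a class of negatively oriented embedded Laurent polynomials, called \emph{regular}, with three properties. It contains $z^{-1}$. Its members are complete. If $a$ is regular and Laurent polynomials $a_j$ tend to $a$ uniformly near $\partial\bbD$, then $a_j$ is regular for large $j$.
\end{theorem}

We now deduce Theorems~\ref{T4.1}--\ref{T4.3} from these two. For a $C^2$ embedding $a$, write the harmonic measure of $\Omega_a$ at $\xi$ as the image under $a$ of $P_a(\xi,\theta)\,d\theta/2\pi$.

\begin{lemma}\label{L4.6}
$P_a(\xi,\theta)$ is positive and jointly continuous in $a\in C^2$, $\xi\in\Omega_a$ and $\theta$. If $a$ is a negatively oriented embedded Laurent polynomial, then
\begin{equation}\label{4.4}
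\Theta(\sigma)=\max_\theta\int P_a(\xi,\theta)\,d\sigma(\xi).
\end{equation}
\end{lemma}

\begin{proof}
Use the double layer solution of the Dirichlet problem \cite[Ch.~6]{Kre}. Let $k_a(\xi,\theta)=\pm\pi^{-1}\partial_\theta\arg(a(e^{i\theta})-\xi)$, with the sign of the orientation. For $\xi$ on the curve, this is a continuous kernel on $\partial\bbD\times\partial\bbD$ that depends continuously on $a\in C^2$. If $K_a$ is the operator with this kernel, then $1+K_a$ and its transpose are invertible on $C(\partial\bbD)$, and
\[
P_a(\xi,\cdot)=2\pi(1+K_a^t)^{-1}k_a(\xi,\cdot).
\]
This gives continuity. Positivity is Hopf's lemma.

For \eqref{4.4}, let $\lambda=a(e^{t+i\theta})$ with $t>0$ small. Then $\log\rho(\lambda)=t$. Since harmonic measure is given by the normal derivative of the Green's function, $g_\Omega(\lambda,\xi)=tP_a(\xi,\theta)+O(t^2)$.
\end{proof}

\begin{proof}[Proof that Theorems~\ref{T4.4} and \ref{T4.5} imply Theorem~\ref{T4.3}]
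Let $c=1-\eps/2$ and $a_1=z^{-1}$. By \eqref{4.4}, both $c\delta_0$ and $c\delta_\xi$ are light for $a_1$ if $\xi\neq0$ is small. Suppose $a_j$ is regular, has degree $d_j$, and both measures are light for it. Apply Theorem~\ref{T4.4} to $c\delta_0$ if $j$ is odd and to $c\delta_\xi$ if $j$ is even. Put
\[
a_{j+1}=a_j+p_n+e^{-n/j}(z^n+z^{-n}),\qquad n=n_j .
\]
As $n\to\infty$, the added terms tend to $0$ in $X$ and uniformly near $\partial\bbD$. So we can choose $n_j$ so large that $a_{j+1}$ is regular, both measures remain light, and all added frequencies exceed $d_j$ in modulus. We can also make the steps so small that $a_j$ converges to some $a$ in the given neighborhood.

The matrix $T_n$ sees only frequencies of modulus less than $n$. Hence $T_{n_j}(a)=T_{n_j}(a_j+p_{n_j})$, which gives the multiplicities. Also $\hat a(\pm n_j)=e^{-n_j/j}$, which gives \eqref{1.4}.

If we omit the terms $z^{-n}$, then $a-z^{-1}$ is analytic in $\bbD$. By \eqref{1.3}, the symbol $a(sz)$ with $s<1$ proves the last assertion.
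\end{proof}

\begin{lemma}\label{L4.7}
Let $\mathcal U\subset X$ be an open set of transversal symbols. Suppose every Laurent polynomial in $\mathcal U$ has a well for which $\sigma$ is light. Then for generic $a\in\mathcal U$, some limit point $\mu$ of $\mu_n(a)$ obeys $\mu\ge\sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal V_l$ be the set of $a\in\mathcal U$ for which some $T_n(a)$ with $n\ge l$ has, for each $j$, at least $\lfloor c_jn\rfloor$ eigenvalues in $|\lambda-\xi_j|<1/l$. It is open. By Theorems~\ref{T4.5}(a) and \ref{T4.4}, it is dense in $\mathcal U$. Every $a\in\bigcap_l\mathcal V_l$ has the stated property.
\end{proof}

\begin{proof}[Proof that Theorems~\ref{T4.4} and \ref{T4.5} imply Theorem~\ref{T4.1}]
The set of $a$ with $\min(|\hat a(k)|,|\hat a(-k)|)>e^{-k/l}$ for some $k\ge l$ is open. It is dense, since we may add $2e^{-k/l}(z^k+z^{-k})$, with $k$ large, to a Laurent polynomial. So \eqref{1.4} is generic.

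The transversal symbols are open and dense in the separable space $X$. It therefore suffices to prove generic divergence near a given transversal $a_0$. The substitution $z\mapsto1/z$ takes admissible spaces to admissible spaces, so we may assume that $a_0$ has a well. Fix a closed disk $\Delta$ in that well.

Cover $a_0(\partial\bbD)$ by finitely many small disks, each cut by the curve into two pieces by one arc or into four by a cross. This description persists for $a$ in a small neighborhood $\mathcal U$ of $a_0$, and $\Delta$ stays in a well $\Omega$ of $a$, at a distance from $\partial\Omega$ that is bounded below. In each covering disk that meets $\Omega$, the part in $\Omega$ is the piece of least winding number, which lies on one side of each arc. The curvatures are uniformly bounded. Hence there is $\eta>0$, independent of $a\in\mathcal U$, such that every point of $\partial\Omega$ lies on the boundary of a disk $|\lambda-\lambda_*|<\eta$ disjoint from $\Omega$. Comparison with the exterior of this disk gives
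\[
g_\Omega(\lambda,\xi)\le\frac12\log\biggl(1+\frac{(|\lambda-\lambda_*|^2-\eta^2)(|\xi-\lambda_*|^2-\eta^2)}{\eta^2|\lambda-\xi|^2}\biggr).
\]
Using the boundary point nearest to $\lambda$, we get $g_\Omega(\lambda,\xi)\le C\dist(\lambda,\partial\Omega)$ near $\partial\Omega$. Here $C$ is independent of $a\in\mathcal U$ and $\xi\in\Delta$.

If $a\in\mathcal U$ is a Laurent polynomial, write $\lambda=a(\zeta)$ with $|\zeta|=\rho(\lambda)$. As $\lambda\to\partial\Omega$,
\[
\dist(\lambda,\partial\Omega)\le|a(\zeta)-a(\zeta/|\zeta|)|\le\Bigl(\max_{\partial\bbD}|a'|+o(1)\Bigr)\log\rho(\lambda).
\]
So there is a single $c>0$ such that $c\delta_\xi$ is light for all such $a$ and all $\xi\in\Delta$.

Apply Lemma~\ref{L4.7} to each $\xi$ in a countably infinite subset of $\Delta$. For generic $a\in\mathcal U$, a limit of the whole sequence $\mu_n(a)$ would have infinitely many atoms of mass at least $c$. This is impossible.
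\end{proof}

\begin{proof}[Proof that Theorems~\ref{T4.4} and \ref{T4.5} imply Theorem~\ref{T4.2}]
For any embedding, the eigenvalues are bounded by $\|a\|_\infty$. By the finite section theorem, they eventually leave each compact subset of $\bbC\setminus\ol{\Omega_a}$. Also $n^{-1}\operatorname{tr}T_n(a)^k\to\int a^k\,d\theta/2\pi$. This is clear for Laurent polynomials and follows in general by uniform approximation. So every limit point lies in $\mathfrak M(a)$.

For the converse, we may assume negative orientation. Consider the countably many $\sigma=\sum c_j\delta_{\xi_j}$ with $c_j\in\mathbb Q$ and $\xi_j\in\mathbb Q+i\mathbb Q$. Let $\mathcal U_\sigma$ be the set of negatively oriented embeddings with
\begin{equation}\label{4.5}
\operatorname{supp}\sigma\subset\Omega_a,\qquad\max_\theta\int P_a(\xi,\theta)\,d\sigma(\xi)<1 .
\end{equation}
By Lemma~\ref{L4.6}, it is open and Lemma~\ref{L4.7} applies to it. So a generic $a$ has, for each such $\sigma$ obeying \eqref{4.5}, a limit point that dominates $\sigma$.

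Fix such an $a$ and $\mu\in\mathfrak M(a)$. Let $w\colon\ol{\Omega_a}\to\ol\bbD$ be a Riemann map. By Lemma~\ref{L4.6}, $w_*\nu_a$ has a continuous positive density $f$. By Mergelyan's theorem and \eqref{4.1}, $\int w^k\,d\mu=\int w^k\,d\nu_a$ for $k\ge0$.

For $s<1$, let $\sigma_s$ be the image of $\mu$ under $\lambda\mapsto w^{-1}(sw(\lambda))$. Comparing moments, the balayage of $w_*\sigma_s$ onto $\partial\bbD$ has density $f_s$, the Poisson integral of $f$ at radius $s$. Hence
\[
\int P_a(\xi,\theta)\,d\sigma_s(\xi)=\frac{f_s}{f}\bigl(w(a(e^{i\theta}))\bigr)\to1
\]
uniformly as $s\uparrow1$, while $\sigma_s\to\mu$ weakly. Multiply $\sigma_s$ by a constant slightly below $1$ and discretize it. This produces measures $\sigma^{(i)}$ in our countable family that obey \eqref{4.5} and tend to $\mu$.

Choose limit points $\mu^{(i)}\ge\sigma^{(i)}$. The mass of $\mu^{(i)}-\sigma^{(i)}$ tends to $0$, so $\mu^{(i)}\to\mu$. The set of limit points is closed, so it contains $\mu$.
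\end{proof}

It remains to prove Theorem~\ref{T4.5}, which we do in Section~\ref{s5}, and Theorem~\ref{T4.4}, which we do for $\kappa=1$ in Section~\ref{s6} and for $\kappa\ge2$ in Section~\ref{s7}.

\section{The Completeness Result}\label{s5}

For $h\in\mathcal H$, put
\begin{equation}\label{5.1}
G_h(z)=\ell_h\bigl(b_+(z,\cdot)^{-2}\bigr).
\end{equation}
This is analytic on the open set of $z$ for which $b_+(z,\cdot)$ has no zero in $\ol\Omega$. That set contains $\bbD$ and every $z\ne0$ with $a(z)\notin\ol\Omega$. The Taylor coefficients of $G_h$ at $0$ are $\ell_h(\phi_k)$.

Suppose $|z|>r$ and $a(z)\in W\setminus\ol\Omega$. Write $b_+^{-2}=z^{-2\kappa}b_-^2(\lambda-a(z))^{-2}$ and move the contour in \eqref{4.2} out to $\partial W$. It crosses one double pole, so
\begin{equation}\label{5.2}
\partial_\lambda\bigl[h(\lambda)b_-(z,\lambda)^2\bigr]\Big|_{\lambda=a(z)}=J_h(z)-z^{2\kappa}G_h(z),
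\end{equation}
where
\[
J_h(z)=\frac1{2\pi i}\oint_{\partial W}\frac{h(\lambda)b_-(z,\lambda)^2}{(\lambda-a(z))^2}\,d\lambda .
\]
The function $J_h$ is analytic wherever $|z|>r$ and $a(z)\in W$. Also, $b_-$ is bounded and bounded away from $0$ for $|z|\ge r$ and $\lambda\in\ol W$.

\begin{proof}[Proof of Theorem~\ref{T4.5}{\rm(a)} when $a$ has a double point]
Since $a(\partial\bbD)$ is not a Jordan curve, there is $z_0\in\partial\bbD$ with $a(z_0)\notin\ol\Omega$. We first show that $(a,\Omega)$ is complete under the following condition.
\begin{enumerate}
\item[$(*)$] There is an open disk $\Delta\subset\{|z|>1\}$ on which $a$ is univalent, with $\ol\Omega\subset a(\Delta)\subset W$. There is also a segment from $z_0$ to some $z_1\in\Delta$ on which $a$ omits $\ol\Omega$.
\end{enumerate}
Suppose $G_h=0$ on $\bbD$. By continuation along the segment, $G_h=0$ near $z_1$. Substitute $z=(a|_\Delta)^{-1}(\lambda)$ in \eqref{5.2}. We see that near $a(z_1)$, $h$ solves an equation $h'=Ah+B$ with $A$ and $B$ analytic on $a(\Delta)$. As $a(\Delta)$ is simply connected, this solution extends to all of $a(\Delta)$. The extension agrees with $h$ on the connected set $a(\Delta)\setminus\ol\Omega$. So $h$ is entire, and it vanishes at infinity. Thus $h=0$.

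Now we arrange $(*)$ by a perturbation. Choose $\delta\in(0,1)$ so that $a$ omits $\ol\Omega$ on $[z_0,(1+\delta)z_0]$. Let $\Delta_0=\{|z-3z_0|<1\}$ and
\[
K=\{|z|\le1+\delta\}\cup[(1+\delta)z_0,2z_0]\cup\ol{\Delta_0}.
\]
On $\ol{\Delta_0}$, let $f$ be a univalent map into $W$ with $f(\Delta_0)\supset\ol\Omega$. On the segment, let $f$ be a path in the connected set $\bbC\setminus\ol\Omega$ from $a((1+\delta)z_0)$ to $f(2z_0)$.

The function equal to $0$ on $|z|\le1+\delta$ and to $f-a$ on the rest of $K$ is continuous on $K$ and analytic in its interior. The complement of $K$ is connected. By Mergelyan's theorem, this function is a uniform limit of polynomials $q_j$. Since $q_j\to0$ on $|z|\le1+\delta$, Cauchy's estimate shows that $q_j\to0$ in $X$.

By Rouch\'e's theorem, the same $r$ and $W$ serve for $a+q_j$ when $j$ is large, and the corresponding wells tend to $\Omega$. So $(*)$ holds for $a+q_j$, with $\Delta$ a disk slightly smaller than $\Delta_0$ and $z_1$ near its edge.
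\end{proof}

For an embedding there is no such $z_0$, and we use analytic Fredholm theory instead.

\begin{proof}[Proof of the rest of Theorem~\ref{T4.5}]
Let $a$ be a negatively oriented embedded Laurent polynomial. Take $r$ so close to $1$ that $a$ is univalent near the annulus $\mathbb A=\{r\le|z|\le1/r\}$. For $\zeta\in\partial\bbD$,
\begin{equation}\label{5.3}
\frac{z(a(z)-a(\zeta))}{1-z/\zeta}=b_-(z,a(\zeta))\,v(z,\zeta),\qquad
v=\frac{b_+(z,a(\zeta))}{1-z/\zeta}.
\end{equation}
The left side has no zeros in $\mathbb A$, and \eqref{5.3} is its Wiener--Hopf factorization. In particular, $v$ has no zeros in $|z|\le1/r$, so $[z^j]v^{-2}=O(r^j)$. Multiplying $v^{-2}$ by $(1-z/\zeta)^{-2}$, we get
\begin{equation}\label{5.4}
\phi_k(a(\zeta))=(k+1)c(\zeta)\zeta^{-k}+O(1),\qquad c(\zeta)=v(\zeta,\zeta)^{-2}\ne0 .
\end{equation}

On $L^2(\partial\bbD)$, let $\Pi$ be the projection onto nonpositive frequencies. Define
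\begin{align*}
\mathcal Lg&=\sum_{k\ge0}\hat g(-k)\,\frac{\phi_k\circ a}{k+1},\\
(\mathcal Cg)(\zeta)&=\sum_{k\ge1}\hat g(-k)\zeta^{-k}
+\frac1{2\pi i}\oint_{\partial\bbD}\Bigl(\frac{a'(z)}{a(\zeta)-a(z)}-\frac1{\zeta-z}\Bigr)g(z)\,dz .
\end{align*}
By \eqref{5.4}, $\mathcal L-c\Pi$ is Hilbert--Schmidt. The kernel in the last integral is analytic, so $\mathcal C-\Pi$ is compact.

The operator $\mathcal C$ gives the boundary values from inside $\Omega$ of the Cauchy integral, pulled back by $a$. So it is a projection onto the closure $H$ of $\{f\circ a\mid f\text{ analytic near }\ol\Omega\}$. Put
\begin{equation}\label{5.5}
\mathcal M_a=\mathcal L+1-\mathcal C=c\Pi+(1-\Pi)+\text{compact}.
\end{equation}
Since $[c,\Pi]$ is compact, $c^{-1}\Pi+1-\Pi$ is a parametrix, so $\mathcal M_a$ is Fredholm. We call $a$ \emph{regular} if $\mathcal M_a$ is invertible.

(b) For $a=z^{-1}$ we have $\mathcal L=\mathcal C=\Pi$, so $\mathcal M_a=1$.

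In general, $\mathcal C\mathcal M_a=\mathcal L$. So if $a$ is regular, $\mathcal L$ maps onto $H$, and the $\phi_k\circ a$ span a dense subspace of $H$. Each $\ell_h$ is continuous in the $L^2$ norm on $\partial\Omega$, because $h$ is bounded. If $\ell_h$ kills every $\phi_k$, it therefore kills every power of $\lambda$. Then the Laurent coefficients of $h$ at infinity vanish, so $h=0$. Thus regular symbols are complete.

The factors in \eqref{5.3} are exponentials of Cauchy integrals of the logarithm of the left side. So the construction makes sense for all analytic symbols uniformly close to $a$ near $\mathbb A$, with uniform bounds, and the matrix elements of $\mathcal M_a$ depend analytically on the symbol. Hence $a\mapsto\mathcal M_a$ is analytic, and so continuous, in operator norm. Since $\mathbb A$ can be arbitrarily thin, the last assertion of (b) follows.

(a) Write $a(e^{i\theta})=\psi(e^{-i\tau(\theta)})$, where $\psi\colon\bbD\to\Omega$ is a Riemann map and $\tau'>0$. Deform $\tau$ linearly to the identity. Then deform $\psi$ to an affine map through $\psi(0)+(\psi(sw)-\psi(0))/s$, and deform that affine map to the identity. This joins $a$ to $z^{-1}$ by a path of embeddings that is continuous in $C^\infty$.

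For large $d$, the Fourier partial sums of order $d$ along this path form a path of embeddings with the same endpoints. So $a$ and $z^{-1}$ lie in one component of the open set of embeddings among Laurent polynomials of degree at most $d$. On this component, $\mathcal M$ is an analytic Fredholm family that is invertible at one point. By the analytic Fredholm theorem, it is invertible on a dense subset.
\end{proof}

\section{The $\kappa=1$ Result}\label{s6}

From now on, $(a,\Omega)$ is complete. We first invert the linear term in \eqref{2.6}. The next two results hold for every $\kappa$.

\begin{lemma}\label{L6.1}
There is $C$ such that $\|h\|\le C\sum_k|\ell_h(\phi_k)|$ for all $h\in\mathcal H$.
\end{lemma}

\begin{proof}
If not, there are $h_j$ with $\|h_j\|=1$ and $\sum_k|\ell_{h_j}(\phi_k)|\to0$. Then $G_{h_j}\to0$ uniformly on $\bbD$.

By \eqref{2.1}, each $\lambda\notin\ol\Omega$ close to $\partial\Omega$ equals $a(z)$ for some $z$ with $r<|z|<1$. For these $z$, $J_{h_j}(z)$ is uniformly bounded. So \eqref{5.2} bounds $h_j'$ near $\partial\Omega$, uniformly in $j$. Away from $\partial\Omega$, Cauchy's estimate does the same.

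As $\partial\Omega$ is piecewise smooth without cusps, the $h_j$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem and the maximum principle, a subsequence converges in $\mathcal H$. The limit has norm $1$ and kills every $\phi_k$, contradicting completeness.
\end{proof}

Write $f\equiv g$ if $f-g$ vanishes to order at least $\lfloor c_jn\rfloor$ at each $\xi_j$. For $x\in\bbC^{M+1}$, write $\phi_x=\sum_{k=0}^Mx_k\phi_k$.

\begin{proposition}\label{P6.2}
Let $\Theta(\sigma)<\vartheta<1$ and $M=\lfloor\frac12(1+\vartheta)n\rfloor$. Fix a sufficiently small $t>0$. For large $n$, there is a linear map $R_n$ from functions analytic near $\operatorname{supp}\sigma$ to $\bbC^{M+1}$, depending on only finitely many Taylor coefficients, such that $f\equiv\phi_{R_nf}$ and
\begin{align}
\|R_nf\|_1&\le Cn\sup_{\partial\Omega}|f|
&&\text{if $f$ is analytic near }\ol\Omega,\label{6.1}\\
\|R_nf\|_1&\le Cne^{\vartheta tn}\sup_{\partial\Omega_t}|f|
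&&\text{if $f$ is analytic near }\ol{\Omega_t}.\label{6.2}
\end{align}
\end{proposition}

\begin{proof}
Take $t$ so small that $\operatorname{supp}\sigma\subset\Omega_t$ and $g_\sigma\le\vartheta t$ on $\partial\Omega_t$. Let $\mathcal H_n\subset\mathcal H$ consist of the rational functions whose only poles are at the $\xi_j$, with orders at most $\lfloor c_jn\rfloor$. For $h\in\mathcal H_n$, $\ell_h(f)$ is the sum of the residues of $hf$, which makes sense for any $f$ analytic near $\operatorname{supp}\sigma$. We have $f\equiv0$ if and only if $\ell_h(f)=0$ for all $h\in\mathcal H_n$.

The function $\log|h|-ng_\sigma$ is subharmonic in $\Omega$, so $|h|\le\|h\|e^{ng_\sigma}$ there. Integrating over $\partial\Omega$ or $\partial\Omega_t$ gives, in the two cases of the proposition,
\begin{equation}\label{6.3}
|\ell_h(f)|\le C\|h\|\sup_{\partial\Omega}|f|,\qquad
|\ell_h(f)|\le C\|h\|e^{\vartheta tn}\sup_{\partial\Omega_t}|f| .
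\end{equation}
Apply the second bound to $\phi_k$, using \eqref{2.4} with $s$ close to $e^t$. Since $\frac12(1+\vartheta)>\vartheta$,
\[
\sum_{k>M}|\ell_h(\phi_k)|\le C\|h\|e^{\vartheta tn}s^{-M}=o(1)\|h\| .
\]
Put $Ah=(\ell_h(\phi_k))_{k=0}^M$. By Lemma~\ref{L6.1}, for large $n$,
\begin{equation}\label{6.4}
\|h\|\le C\|Ah\|_1\le C\sqrt n\,\|Ah\|_2\qquad(h\in\mathcal H_n).
\end{equation}
Thus $Ah\mapsto\ell_h(f)$ is a well-defined functional on the range of $A$. Extend it by zero on the orthogonal complement, write it as $y\mapsto\sum x_ky_k$, and set $R_nf=x$.

Then $\ell_h(f-\phi_x)=0$ for all $h\in\mathcal H_n$, so $f\equiv\phi_x$. The bounds follow from \eqref{6.3}, \eqref{6.4} and $\|x\|_1\le\sqrt n\,\|x\|_2$.
\end{proof}

As in \cite{Sim}, the direct estimate now solves the inverse problem, because the error in the Born approximation is of higher exponential order.

\begin{proof}[Proof of Theorem~\ref{T4.4} for $\kappa=1$]
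Choose $\vartheta$, $M$ and $t$ as in Proposition~\ref{P6.2}, and let $\gamma=\frac12(1-\vartheta)t$. For $\|x\|_1\le e^{-\gamma n}$, put
\[
p_x=\sum_{k=0}^Mx_kz^{n-1-k},\qquad\mathcal F(x)=R_n\bigl(Y(\cdot,p_x)+\phi_x\bigr).
\]
By Theorem~\ref{T2.1}(b) and \eqref{6.2},
\[
\|R_nY(\cdot,0)\|_1=\tO(e^{-(1-\vartheta)tn})=\tO(e^{-2\gamma n}).
\]
By Theorem~\ref{T2.1}(c) and \eqref{6.1},
\[
\bigl\|R_n\bigl(Y(\cdot,p_x)-Y(\cdot,0)+\phi_x\bigr)\bigr\|_1
=\tO\bigl(r^{(1-\vartheta)n/2}e^{-\gamma n}+e^{-2\gamma n}\bigr).
\]
So for large $n$, the continuous map $\mathcal F$ sends the ball $\|x\|_1\le e^{-\gamma n}$ into itself. By Brouwer's theorem it has a fixed point $x$.

At that point, $Y(\cdot,p_x)+\phi_x\equiv\phi_x$, that is, $Y(\cdot,p_x)\equiv0$. By Theorem~\ref{T2.1}(a), $p_n=p_x$ gives the required eigenvalues. Its lowest frequency is at least $n-1-M$, which exceeds $\gamma n$ after we decrease $\gamma$.
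\end{proof}

\section{The $\kappa\ge2$ Result}\label{s7}

When $\kappa\ge2$, the determinant of $Y$ is not close to linear in $p$. We add one monomial to $p$, much larger than the other terms, that makes a $(\kappa-1)\times(\kappa-1)$ block of $Y$ invertible. The Schur complement of that block then plays the role of the scalar $Y$ in Section~\ref{s6}.

\begin{proof}[Proof of Theorem~\ref{T4.4} for $\kappa\ge2$]
Apply Proposition~\ref{P6.2} with $\vartheta=\frac1{10}$, taking $t$ so small that also $r^{2/5}<e^{-t}$. Let $E=e^{-tn}$. For $\|x\|_1\le E^{4/5}$, put
\begin{equation}\label{7.1}
p_x=E^{1/2}z^{n+1-\kappa}+\sum_{k=0}^Mx_kz^{n+1-2\kappa-k}.
\end{equation}
This has the form \eqref{2.5} with $L=M+2\kappa-2$. For large $n$, we have $r^{n-L}\le E$ and $\|p_x\|_1\le2E^{1/2}$. By Theorem~\ref{T2.1}(b) and (c), uniformly on $\ol{\Omega_t}$,
\begin{equation}\label{7.2}
Y_{ij}(\cdot,p_x)=-E^{1/2}\phi_{\kappa-2-i-j}-\sum_{k=0}^Mx_k\phi_{k+2\kappa-2-i-j}+\tO(E).
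\end{equation}
By \eqref{2.4} with $s=1$, the sum in \eqref{7.2} is $O(E^{4/5})$.

Let $Y'$ be the block with $i,j\le\kappa-2$. The matrix $(\phi_{\kappa-2-i-j})_{i,j\le\kappa-2}$ vanishes below its antidiagonal and equals $\phi_0=b_+(0,\lambda)^{-2}\ne0$ on it. So $Y'$ is invertible on $\ol{\Omega_t}$, with inverse $O(E^{-1/2})$.

In the last row and column, the first term of \eqref{7.2} is absent. Those entries are therefore $O(E^{4/5})$, and the corner entry is $-\phi_x+\tO(E)$. The Schur complement $F_x=\det Y/\det Y'$ is thus analytic near $\ol{\Omega_t}$, and
\[
F_x=-\phi_x+\tO(E)+O(E^{8/5-1/2})=-\phi_x+\tO(E).
\]
By \eqref{6.2},
\[
\|R_n(F_x+\phi_x)\|_1=\tO(E^{9/10}).
\]
So for large $n$, the continuous map $x\mapsto R_n(F_x+\phi_x)$ sends the ball $\|x\|_1\le E^{4/5}$ into itself and has a fixed point. There $F_x\equiv0$, and hence $\det Y(\cdot,p_x)\equiv0$. By Theorem~\ref{T2.1}(a), $p_n=p_x$ has the required properties, for any $\gamma<\min(t/2,2/5)$.
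\end{proof}

\end{document}
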